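\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}

\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\df}{\stackrel{\rm def}{=}}
\DeclareMathOperator{\dv}{div}

\numberwithin{equation}{section}
\begin{document}

\title[Inviscid primitive equations with Rayleigh friction]
{Global well-posedness for the 3D inviscid primitive equations with Rayleigh friction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the three-dimensional rotating primitive equations with Rayleigh friction and with no viscosity or diffusion, in the usual periodic symmetry class. Sobolev perturbations of any smooth stable stratification, of size at most a fixed multiple of the friction coefficient, generate unique global solutions, which converge to the rearrangement of the initial buoyancy. The same holds for the Boussinesq equations in a thin layer, uniformly in the aspect ratio $\delta$, and the hydrostatic approximation is valid for all time with error $O(\delta^2)$.
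\end{abstract}

\maketitle

\section{Introduction}\label{s1}

This paper concerns the three-dimensional inviscid, non-diffusive primitive equations with Rayleigh friction,
\begin{equation}\label{PE}
\left\{
\begin{array}{l}
\p_t u+v\cdot\na u+\alpha u+fu^\perp+\na_h p=0,\\
\p_z p=b,\\
\p_t b+v\cdot\na b=0,\qquad \dv v=0,\\
u|_{t=0}=u_0,\quad b|_{t=0}=b_0.
\end{array}
\right.
\end{equation}
Here $x=(x_1,x_2)$ and $z$ are the horizontal and vertical variables, $v=(u,w)$ is the velocity with horizontal part $u=(u_1,u_2)$, $u^\perp=(-u_2,u_1)$, $p$ is the pressure and $b$ is the buoyancy. The constants $\alpha>0$ and $f\in\R$ are the friction coefficient and the Coriolis parameter.

The primitive equations are the basic model of large-scale atmospheric and oceanic flow, and linear friction is a standard way to represent drag in them (see, e.g., \cite{Gill}). System \eqref{PE} is the formal limit, as the aspect ratio $\delta$ of the layer tends to zero, of the rescaled damped Boussinesq equations
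\begin{equation}\label{BE}
\left\{
\begin{array}{l}
\p_t u+v\cdot\na u+\alpha u+fu^\perp+\na_h p=0,\\
\delta^2(\p_t w+v\cdot\na w+\alpha w)+\p_z p=b,\\
\p_t b+v\cdot\na b=0,\qquad \dv v=0.
\end{array}
\right.
\end{equation}
When $\delta=0$, the vertical velocity $w=-\int_0^z\dv_h u$ has one horizontal derivative less than $u$, and so does the term $w\,\p_zu$. Friction is of order zero and cannot make up for this loss.

With full viscosity and diffusion, the primitive equations are globally well-posed by Cao--Titi \cite{CT}; see Li--Titi \cite{LT} for the viscous hydrostatic limit. Recently Luo--Wang \cite{LW} proved global stability of a linear stratification in two dimensions without diffusion but with full viscosity; see also \cite{FLMW} for a viscous three-dimensional model. With vertical dissipation only, small global solutions are known for analytic data \cite{PZZ,AN}.

Much less is known without viscosity. For homogeneous fluids the equations are locally well-posed for analytic data \cite{KTVZ} or convex velocity profiles \cite{Br,MW}, but they are ill-posed in Sobolev spaces in general \cite{Re,HN}, and smooth solutions may blow up \cite{CINT}. Under random damping, small analytic data give global solutions with high probability \cite{HLL}. For stably stratified fluids, Bianchini--Coti Zelati--Ertzbischoff \cite{BCE} proved ill-posedness near certain shear flows that violate the Miles--Howard criterion. Bianchini--Duch\^ene \cite{BD} obtained local Sobolev solutions and the hydrostatic limit after adding an isopycnal diffusivity. They point out that without such a term even local well-posedness in finite regularity is an open problem. For the non-hydrostatic equations, the estimates of \cite{DLS,Fr} are local in time, and are uniform in $\delta$ only under additional smallness assumptions. Global stability for the damped Boussinesq equations at a fixed aspect ratio was established in \cite{Wan,CCL,JK,BC}.

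We show that friction alone suffices for global well-posedness of \eqref{PE} in Sobolev spaces near any stable stratification, and for the validity of the hydrostatic approximation on the whole time axis.

Let $\T=\R/2\pi\mathbb Z$. A \emph{stable profile} is an odd function $\beta_*:\R\to\R$ whose derivative is positive and $2\pi$-periodic. We work in the class
\begin{equation}\label{sym}
\begin{aligned}
&u,\ w,\ b-\beta_*,\ p-\textstyle\int_0^z\beta_*\ \text{ are defined on }\T^3,\\
&u,\ p\ \text{ are even in }z,\qquad w,\ b\ \text{ are odd in }z.
\end{aligned}
\end{equation}
Such solutions describe a flow in the channel $\T^2\times(0,\pi)$ with impermeable walls. If $\p_zb_0>0$, let $\zeta(x,\cdot)$ be the inverse of $b_0(x,\cdot)$. The increasing rearrangement $\beta=\beta(z)$ of $b_0$ is the stable profile given by
\begin{equation}\label{rearr}
\beta^{-1}(r)\df\langle\zeta(\cdot,r)\rangle_h ,
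\end{equation}
where $\langle\cdot\rangle_h$ is the average over $x\in\T^2$. Our result reads as follows.

\begin{thm}\label{t1}
Let $s\ge20$ be an even integer, $f\in\R$, and let $\beta_*$ be a smooth stable profile. There are $c_0,C_0>0$, depending only on $s,f,\beta_*$, with the following property. Let $0<\alpha\le1$. Let $u_0$ be even and $b_0$ odd in $z$, with $\dv_h\int_\T u_0\,dz=0$ and
\begin{equation}\label{small}
\varepsilon\df\|(u_0,b_0-\beta_*)\|_{H^{s+5}(\T^3)}\le c_0\alpha .
\end{equation}
Put $w_0=-\int_0^z\dv_hu_0$.

{\rm(i)} For every $0\le\delta\le c_0\alpha$, system \eqref{BE} has a global solution $(u^\delta,w^\delta,b^\delta)$ in the class \eqref{sym} with these data. For $t\ge0$ and $0\le m\le s-1$,
\begin{equation}\label{decay}
\|(u^\delta,\delta w^\delta,b^\delta-\beta)(t)\|_{H^m}\le C_0\,\varepsilon\,(1+\alpha t)^{-\frac{s-1-m}{2}}.
\end{equation}
It is the only solution in the class \eqref{sym} with $(u,\delta w,b-\beta)\in L^\infty_{\rm loc}([0,\infty);H^{s-1})$. The case $\delta=0$ is system \eqref{PE}.

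{\rm(ii)} For $0<\delta\le c_0\alpha$,
\begin{equation}\label{limit}
\sup_{t\ge0}\|(u^\delta-u^0,\,b^\delta-b^0)(t)\|_{H^{s-11}}\le C_0\,\frac{\varepsilon}{\alpha}\,\delta^2 .
\end{equation}
\end{thm}

\begin{rem}
To our knowledge, this is the first global well-posedness result in finite regularity for the primitive equations without viscosity and diffusion, and the first all-time justification of the hydrostatic limit in that setting. The profile need not be close to a linear one. Data independent of $x_2$ give the two-dimensional case, and $\alpha>1$ reduces to $\alpha=1$ by rescaling time, which changes $f$ and $\beta_*$. We have not optimized the number of derivatives, and we do not claim that the threshold \eqref{small} is sharp.
\end{rem}

\begin{rem}
The stratification is essential. If $f=0$ and $b=0$, the substitution $u(t)=e^{-\alpha t}\tilde u((1-e^{-\alpha t})/\alpha)$ turns \eqref{PE} into the hydrostatic Euler equations, which are ill-posed near arbitrarily small shear flows \cite{Re,HN}.
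\end{rem}

The proof rests on three ingredients.
\begin{enumerate}
\item[$\bullet$] We estimate not the derivatives of the solution, but their integrals of order $\frac12$ along particle paths. Velocities are averaged as vector fields and forces as one-forms, so the pressure still drops out. The terms containing $w\,\p_zu$ then add up to a time derivative. This is a time-dependent, nonlinear form of Howard's substitution in the proof of the Miles--Howard criterion \cite{Mi,Ho}, and the resulting energy plays the role of the wave action of \cite{BG}. In the error terms we replace $w$ by the material derivative of the buoyancy perturbation and integrate by parts in time, a device used by Wan \cite[Section 4]{Wan}.

\item[$\bullet$] Since $\beta'$ is not constant, $\p_z$ does not commute with the linearized system. We use instead a second-order operator which commutes with it up to a Coriolis error of size $\delta$. For $\delta=0$ it is the Sturm--Liouville operator of the vertical normal modes, cf.\ \cite{DLS}.

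\item[$\bullet$] Decay follows from the potential energy relative to the rearrangement, a standard cross term, and interpolation. Here we follow the scheme of Park \cite{Pa}; see also \cite{BC,LW}.
\end{enumerate}

Section \ref{s2} sets up the perturbation system and the calculus of half-integrals. Section \ref{s3} contains the basic linear estimate, and Section \ref{s4} extends it to higher derivatives. Decay is proved in Section \ref{s5} and Theorem \ref{t1} in Section \ref{s6}. One technical inequality is left to the appendix.

\medskip
\noindent{\bf Notations.} Constants $C,c>0$ depend only on $s,f,\beta_*$, and never on $\alpha,\delta,T$. We write $\na=(\na_h,\p_z)$. The symbol $\p^\kappa$, $\kappa\in\mathbb N^3$, is a spatial derivative, $\p_h^\gamma$ a horizontal one, and $\p_{t,x,z}^\kappa$ a space-time one. The Fourier variables dual to $(x,z)$ are $(k,l)$. We use $(\cdot|\cdot)$ for the inner product of $L^2=L^2(\T^3)$, and $L^r_T(X)$ for $L^r(0,T;X)$.

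\section{Preliminaries}\label{s2}

\subsection{The perturbation system}
By \eqref{small} and $H^{s+5}\subset C^{s+3}$, we have $\p_zb_0\ge c$ if $c_0$ is small. The inverse function theorem and \eqref{rearr} show that $N^2\df\beta'$ satisfies
\begin{equation}\label{N}
N^2\ge c,\qquad \|N^2\|_{C^{s+2}}\le C .
\end{equation}
On sets of functions whose derivatives obey such bounds, inversion is Lipschitz for the $C^s$ distance. Since $\beta_*$ is its own rearrangement, $\|\beta-\beta_*\|_{C^s}\le C\varepsilon$. Set
$$
\theta\df b-\beta,\qquad \eta\df-\theta/N^2,\qquad V\df(u,\delta w),\qquad q\df(V,\eta).
$$
Then
\begin{equation}\label{data}
\|q(0)\|_{H^s}\le C\varepsilon .
\end{equation}
Let $\na_\delta=(\delta\na_h,\p_z)$ and $\mathsf CV=(u^\perp,0)$, and absorb $\int_0^z\beta$ into $p$. For $\delta>0$, system \eqref{BE} becomes
\begin{equation}\label{sys}
\left\{
\begin{array}{l}
(\p_t+\alpha)V+f\mathsf CV+\delta^{-1}(\na_\delta p+N^2\eta\,e_3)=-\cN_V,\\
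\p_t\eta-w=-\cN_\eta,\qquad \dv v=0,
\end{array}
\right.
\end{equation}
where $\cN=(\cN_V,\cN_\eta)=\cQ(q,q)$ and
\begin{equation}\label{Q}
\cQ(q,\dot q)\df v\cdot\na\dot q+\nu w\dot\eta\,e_4,\qquad \nu(z)\df(N^2)'/N^2 .
\end{equation}
A dot always marks a second set of unknowns, never a time derivative.

\subsection{Half-integrals along the flow}
In the rest of this section and in Sections \ref{s3} and \ref{s4}, $v=(u,w)$ is a given divergence-free field on $[0,T]\times\T^3$ with $u$ even and $w$ odd in $z$, and $\rho$ is a given scalar. They need not solve any equation. We assume that they are $C^5$, with
\begin{equation}\label{B}
\sum_{|\kappa|\le5}\|\p_{t,x,z}^\kappa(v,\rho)(t)\|_{L^\infty}\le\mu(t)\df\frac{\lambda\alpha}{(1+\alpha t)^2},\qquad 0<\lambda\le\lambda_0,
\end{equation}
where $\lambda_0$ is a sufficiently small constant. The function $\mu$ decreases, and $\|\mu\|_{L^r(0,\infty)}\le\lambda$ for $1\le r\le\infty$.

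Let $D=\p_t+v\cdot\na$. We call a coefficient $a$ \emph{small} if $|a|+|Da|\le C\mu(t)$. Let $X(t,y)$ be the flow of $v$, and put $F=\na_yX$ and $g^\sharp(t,y)=g(t,X(t,y))$. Thus $\p_tg^\sharp=(Dg)^\sharp$, $\det F=1$ and $\p_tF=(\na v)^\sharp F$, where $(\na v)_{ij}=\p_jv_i$. By \eqref{B},
\begin{equation}\label{F}
|F-I|+|\na_yF|\le C\lambda,\qquad |\p_t\na_yF|+\sum_{j=1}^4|\p_t^jF|\le C\mu(t).
\end{equation}

Throughout, $\tau=t-t'$. For a continuous function $g(t,y)$ and a kernel $n(t,t',y)$, define
$$
Jg(t)\df\int_0^tK(\tau)g(t')\,dt',\qquad
S_ng(t)\df\int_0^t\tau K(\tau)\,n(t,t')g(t')\,dt',
$$
where $K(\tau)=e^{-\tau}/\sqrt{\pi\tau}$. We have $\int_0^\infty K=1$, $K*K=e^{-\tau}$ and $(\tau K)'=\frac12K-\tau K$. In particular $J$ has norm at most one on $L^r_T(L^2)$, and
\begin{equation}\label{Jid}
(\p_t+1)J^2g=g,\qquad J\p_tg=\p_tJg-K(t)g(0).
\end{equation}
For a function $g(t,x,z)$ we define $\cJ g$ by $(\cJ g)^\sharp=Jg^\sharp$, and we set
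$$
[g]_r\df\|\cJ g\|_{L^r_T(L^2)},\qquad [g]_{r,m}\df\sum_{|\kappa|\le m}[\p^\kappa g]_r .
$$

We write $n\in\cK^j$ if the derivatives of $n$ in $(t,t')$ of order at most $j$ are bounded by $C\mu(t')$ for $0\le t'\le t\le T$. By Taylor's formula, $n\in\cK^j$ implies
$$
n_1\df\frac{n(t,t')-n(t,t)}{\tau}\in\cK^{j-1}.
$$

\begin{lemma}\label{l2.1}
{\rm(i)} If $n\in\cK^2$ and $1\le r\le\infty$, then $S_ng(0)=0$ and
$$
\|S_ng\|_{L^1_T(L^2)}+\|\p_tS_ng\|_{L^1_T(L^2)}+\|S_ng\|_{L^\infty_T(L^2)}\le C\lambda\|Jg\|_{L^r_T(L^2)}.
$$
{\rm(ii)} If $n\in\cK^3$, there is $n'\in\cK^2$ such that, for $g$ of class $C^1$ in time,
$$
S_n\p_tg=\tfrac12n(t,t)Jg+S_{n'}g-tK(t)\,n(t,0)g(0).
$$
\end{lemma}

\begin{proof}
Insert $g=(\p_t+1)J^2g$ and integrate by parts. There are no boundary terms, and
\begin{equation}\label{Sn}
S_ng=\int_0^tK(\tau)\big(\tfrac12n-\tau\p_{t'}n\big)J^2g(t')\,dt' .
\end{equation}
For $n\in\cK^1$, the inequalities of Young and H\"older give
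$$
\|S_ng\|_{L^1_T(L^2)}\le C\|\mu J^2g\|_{L^1_T(L^2)}\le C\lambda\|Jg\|_{L^r_T(L^2)}.
$$
Differentiating the definition of $S_n$, we find
$$
\p_tS_ng=\tfrac12n(t,t)Jg+S_{\tilde n}g,\qquad \tilde n=\tfrac12n_1-n+\p_tn .
$$
If $n\in\cK^2$, then $\tilde n\in\cK^1$. This gives the second bound in (i), and the third follows by integration. One integration by parts gives (ii), with $n'=\frac12n_1-n-\p_{t'}n$.
\end{proof}

\begin{lemma}\label{l2.2}
Let $1\le r\le\infty$. Then
\begin{align}
&[ag]_r\le C\|(a,Da)\|_{L^\infty_T(L^\infty)}[g]_r,\label{M1}\\
&[ag]_1+[ag]_\infty\le C\lambda[g]_\infty\quad\text{if $a$ is small},\label{M2}\\
&\|g\|_{L^\infty_T(L^2)}\le\|g(0)\|_{L^2}+[g]_\infty+[Dg]_\infty.\label{rec}
\end{align}
Moreover, let $L_1=-\p_zN^{-2}\p_z$ and $L_2=-N^{-2}\p_z^2$. For even $m\le s$ and $i=1,2$,
\begin{equation}\label{equiv}
[g]_{r,m}\le C\sum_{2j+|\gamma|\le m}[L_i^j\p_h^\gamma g]_r .
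\end{equation}
\end{lemma}

\begin{proof}
We have $J(ag)^\sharp=a^\sharp Jg^\sharp+S_ng^\sharp$ with $n=(a^\sharp(t')-a^\sharp(t))/\tau$. Formula \eqref{Sn} remains valid, and
$$
\big|\tfrac12n-\tau\p_{t'}n\big|=\big|\tfrac12n+(Da)^\sharp(t')\big|\le\tfrac32\sup_{[t',t]}\|Da\|_{L^\infty}.
$$
This gives \eqref{M1} and \eqref{M2}. The identity $g^\sharp=e^{-t}g(0)+J^2(Dg+g)^\sharp$ gives \eqref{rec}. Inequality \eqref{equiv} is proved in the appendix.
\end{proof}

Finally, we average vector fields and one-forms. Define matrix kernels $n^\pm$ by
$$
F(t)F(t')^{-1}=I+\tau n^+,\qquad F(t)^{-\top}F(t')^{\top}=I+\tau n^- .
$$
By \eqref{F},
\begin{equation}\label{npm}
n^\pm\in\cK^3,\qquad n^+(t,t)=(\na v)^\sharp,\qquad n^-(t,t)=-\big((\na v)^\sharp\big)^{\top}.
\end{equation}

\begin{lemma}\label{l2.3}
For a scalar $g$ and a divergence-free field $\dot v$,
\begin{gather}
(\na\cJ g)^\sharp=(J+S_{n^-})(\na g)^\sharp,\label{grad}\\
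\big((J+S_{n^-})(\na g)^\sharp\,\big|\,(J+S_{n^+})\dot v^\sharp\big)=0\quad\text{at each time}.\label{orth}
\end{gather}
\end{lemma}

\begin{proof}
Since $F^\top(\na g)^\sharp=\na_yg^\sharp$, both sides of \eqref{grad} equal $F^{-\top}\na_yJg^\sharp$. Similarly $(J+S_{n^+})\dot v^\sharp=FJ(F^{-1}\dot v^\sharp)$. The left side of \eqref{orth} is therefore $(\na_yJg^\sharp|J(F^{-1}\dot v^\sharp))$. It vanishes because $\det F=1$ implies $\dv_y(F^{-1}\dot v^\sharp)=0$.
\end{proof}

\section{Energy estimate I}\label{s3}

Let $B=N^2(1-\rho)$, so that $B\ge c$. We study the linear system
\begin{equation}\label{lin}
\left\{
\begin{array}{l}
(D+\alpha)\dot u+f\dot u^\perp+\dot w\,\p_zu+\na_h\dot p=G_h,\\
\delta^2(D+\alpha)\dot w+B\xi+\p_z\dot p=\delta G_3,\\
D\xi-\dot w=H,\qquad \dv\dot v=0 .
\end{array}
\right.
\end{equation}
Its usual energy controls only $\delta\dot w$, so the term $\dot w\,\p_zu$ would cost a factor $\delta^{-1}$. The next lemma avoids this.

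\begin{lemma}\label{l3.1}
Assume \eqref{B} and $0<\delta\le1$. Let $(\dot v,\xi)$ be a $C^1$ solution of \eqref{lin}, where $G=G'+G''$ and $G',G'',H$ are continuous. Then $\dot V=(\dot u,\delta\dot w)$ satisfies
\begin{equation}\label{E1}
\begin{aligned}
&[(\dot V,\xi)]_\infty+\alpha^{\frac12}[\dot V]_2\\
&\qquad\le C\Big(\|(\dot V,\xi)(0)\|_{L^2}+[G']_1+\alpha^{-\frac12}[G'']_2+[H]_1\Big).
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
We compose all functions with the flow and drop the sign $\sharp$. Thus $D$ becomes $\p_t$, and $u_z$ means $(\p_zu)^\sharp$. Put
$$
U=J\dot u,\qquad W=J\dot w,\qquad Z=J\xi .
$$
These functions are absolutely continuous in time and vanish at $t=0$. Let $\mathcal X$ be the left side of \eqref{E1}, let $\mathcal D$ be the bracket on its right side, and let $M=\lambda\mathcal X+\mathcal D$. We use three generic symbols:
\begin{itemize}
\item $a$ is a small coefficient;
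\item $R$ is a function with $\|R\|_{L^1_T(L^2)}\le CM$;
\item $P$ is a function with $P(0)=0$ and $\|(P,\p_tP)\|_{L^1_T(L^2)}\le CM$.
\end{itemize}
Then $\|P\|_{L^r_T(L^2)}\le CM$ for every $r$. The functions $aU$, $a\delta W$, $aZ$ and $P$ are of type $R$, and $aP$ is of type $P$.

The third equation of \eqref{lin} reads $\dot w=\p_t\xi-H$. By \eqref{Jid},
\begin{equation}\label{W}
W=\p_tZ+R .
\end{equation}
For $n\in\cK^3$, Lemma \ref{l2.1} gives
\begin{equation}\label{rules}
\begin{aligned}
S_ng&=P&&\text{for }g=\dot u,\ \delta\dot w,\ \xi,\ G,\ H,\\
S_n\p_tg&=\tfrac12n(t,t)Jg+P&&\text{for }g=\dot u,\ \delta\dot w,\ \xi,\\
S_n\dot w&=\tfrac12n(t,t)Z+P.
\end{aligned}
\end{equation}
The last line follows from the first two and $\dot w=\p_t\xi-H$.

\medskip
\noindent{\bf $\bullet$ The averaged velocity.}
Let $\varphi=(J+S_{n^+})\dot v$. By \eqref{npm} and \eqref{rules},
\begin{equation}\label{phi}
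\varphi_h=U+\tfrac12u_zZ+P,\qquad \varphi_3=\p_tZ+R,\qquad \delta\varphi_3=\delta W+P .
\end{equation}
For the second formula we also used \eqref{W}. For the third we applied the first line of \eqref{rules} to $\delta\dot w$.

\medskip
\noindent{\bf $\bullet$ The averaged momentum equation.}
We have $-\na\dot p=E$, where
$$
E_h=(\p_t+\alpha)\dot u+f\dot u^\perp+u_z\dot w-G_h,\qquad
E_3=\delta^2(\p_t+\alpha)\dot w+B\xi-\delta G_3 .
$$
By \eqref{N} and \eqref{B}, the kernels $(u_z(t')-u_z(t))/\tau$ and $(B(t')-B(t))/\tau$ belong to $\cK^3$. Hence $J(u_z\dot w)=u_zW+R$ and $J(B\xi)=BZ+P$. With \eqref{Jid} and \eqref{W}, this yields
$$
\begin{aligned}
JE_h&=(\p_t+\alpha)U+fU^\perp+u_z\p_tZ-JG_h+R,\\
JE_3&=\delta\big\{(\p_t+\alpha)\delta W-JG_3+R\big\}+BZ+P .
\end{aligned}
$$
If $n\in\cK^3$, then also $nu_z(t')\in\cK^3$ and $nB(t')\in\cK^3$. So \eqref{rules} gives
$$
S_nE_h=\tfrac12n(t,t)U+aZ+P,\qquad S_nE_3=\delta R+P .
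$$
Let $\Psi=(J+S_{n^-})E$. Since $n^-_{3i}(t,t)=-\p_zu_i$ for $i=1,2$, we obtain
\begin{equation}\label{Psi}
\begin{aligned}
\Psi_h&=(\p_t+\alpha)U+fU^\perp+u_z\p_tZ-JG_h+R,\\
\Psi_3&=\delta\big\{(\p_t+\alpha)\delta W-JG_3+R\big\}
+\big\{BZ-\tfrac12u_z\cdot U+aZ+P\big\}.
\end{aligned}
\end{equation}

\medskip
\noindent{\bf $\bullet$ The cancellation.}
Write $g_1\simeq g_2$ if
$$
\Big|\int_0^t\!\!\int_{\T^3}(g_1-g_2)\,dy\,dt'\Big|\le CM(\mathcal X+M)\quad\text{for all }t\le T .
$$
The following products are $\simeq0$.
\begin{enumerate}
\item[(a)] $R$ times one of $U,\delta W,Z,P$, with any bounded coefficient. This is H\"older's inequality.
\item[(b)] $P$ times one of $\p_tU,\delta\p_tW,\p_tZ$. This follows by integrating by parts in time.
\item[(c)] $aZ\p_tZ$, since it equals $\frac12\p_t(aZ^2)-\frac12Z^2\p_ta$.
\item[(d)] $JG$ times one of $U,\delta W,aZ,P$. Indeed, each such factor $g$ satisfies $\|g\|_{L^\infty_T(L^2)}+\alpha^{\frac12}\|g\|_{L^2_T(L^2)}\le C(\mathcal X+M)$.
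\end{enumerate}
From \eqref{phi}, \eqref{Psi} and $U^\perp\cdot U=0$ we get
$$
\Psi_h\cdot\varphi_h\simeq\tfrac12\p_t|U|^2+\alpha|U|^2+(u_z\cdot U)\p_tZ+\tfrac12Z\,u_z\cdot\p_tU .
$$
In $\Psi_3\varphi_3$ we use the third formula of \eqref{phi} for the first brace in \eqref{Psi}, and the second formula for the second brace. Since $|\p_tB|\le C\mu$,
$$
\Psi_3\varphi_3\simeq\tfrac12\p_t(\delta^2W^2+BZ^2)+\alpha\delta^2W^2-\tfrac12(u_z\cdot U)\p_tZ .
$$
The three terms containing $u_z$ add up to
$$
\tfrac12u_z\cdot\p_t(ZU)\simeq\tfrac12\p_t(Z\,u_z\cdot U).
$$
Since $(\Psi|\varphi)=0$ by \eqref{orth}, we conclude that
\begin{equation}\label{energy}
\tfrac12\p_t\big(|U|^2+\delta^2W^2+BZ^2+Z\,u_z\cdot U\big)+\alpha\big(|U|^2+\delta^2W^2\big)\simeq0 .
\end{equation}
The quadratic form is uniformly positive, because $B\ge c$ and $|u_z|\le\lambda_0$. Thus $\mathcal X^2\le CM(\mathcal X+M)$, and so $\mathcal X\le CM=C\lambda\mathcal X+C\mathcal D$. For small $\lambda_0$ this is \eqref{E1}.
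\end{proof}

\begin{rem}
The form in \eqref{energy} is positive definite exactly when $B>\frac14|u_z|^2$, which is the condition of Miles and Howard \cite{Mi,Ho}.
\end{rem}

\section{The estimate of $\|\dot q\|_{L^\infty_T(H^{m-1})}$}\label{s4}

The following lemma will be applied both to a solution and to the difference of two solutions. Put $\mathsf h=(\p_zu,\delta\p_zw,\rho)$. Its components are small by \eqref{B}.

\begin{lemma}\label{l4.1}
Assume \eqref{B} and $0<\delta\le\lambda_0\alpha$, and let $2\le m\le s$ be even. Let $\dot q=(\dot V,\dot\eta)=(\dot u,\delta\dot w,\dot\eta)\in C^{m+2}$ solve \eqref{sys} on $[0,T]\times\T^3$, with $\na\dot p\in C^m$, with $\dot w$ odd in $z$, and with an arbitrary right side $\cN$. Define
$$
\begin{aligned}
R_\kappa&\df\p^\kappa\cN-v\cdot\na\p^\kappa\dot q-(\p^\kappa\dot w)\,\mathsf h,\qquad
\cR\df\sum_{|\kappa|\le m}\big([R_\kappa]_1+[R_\kappa]_\infty\big),\\
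Y&\df[\dot q]_{\infty,m}+[\dot w]_{\infty,m-1}+\alpha^{\frac12}[\dot V]_{2,m}.
\end{aligned}
$$
Then
\begin{equation}\label{E2}
Y+\|\dot q\|_{L^\infty_T(H^{m-1})}\le C\big(\|\dot q(0)\|_{H^m}+\cR\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal D=\|\dot q(0)\|_{H^m}+\cR$. Call $g$ \emph{negligible} if
$$
[g]_1+[g]_\infty\le C(\lambda Y+\cR).
$$
Let $a$ be small. By \eqref{M2}, $a\p^\kappa\dot q$ is negligible for $|\kappa|\le m$, and $a\p^\kappa\dot w$ is negligible for $|\kappa|\le m-1$. For $|\kappa|=m$, the function $a\delta\p^\kappa\dot w$ is negligible, and so is $a\p^\kappa\dot w$ if $\kappa_3\ge1$, because $\p_z\dot w=-\dv_h\dot u$.

Call an operator $\Lambda=\sum_{|\kappa|\le m}c_\kappa(z)\p^\kappa$ \emph{good} if $\|c_\kappa\|_{C^2}\le C$ for all $\kappa$, and $\|c_\kappa\|_{C^2}\le C\delta$ when $|\kappa|=m$ and $\kappa_3=0$. We have
$$
\Lambda\cN-v\cdot\na\Lambda\dot q=\sum_\kappa\big(c_\kappa R_\kappa+(\p^\kappa\dot w)\,c_\kappa\mathsf h-wc_\kappa'\,\p^\kappa\dot q\big).
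$$
By \eqref{M1} and the preceding remarks,
\begin{equation}\label{good}
\Lambda\cN-v\cdot\na\Lambda\dot q\ \text{ is negligible for every good }\Lambda .
\end{equation}

\subsection{A commuting operator}
For a vector field $V=(V_h,V_3)$, put
$$
\sigma[V]=\p_zV_h-\delta\na_hV_3,\qquad
\cA V=\big(-\p_z(N^{-2}\sigma[V]),\ \delta\dv_h(N^{-2}\sigma[V])\big),
$$
and let $L=-N^{-2}(\p_z^2+\delta^2\Delta_h)$. Direct computation gives
\begin{equation}\label{A}
\begin{gathered}
\cA\na_\delta p=0,\qquad \cA(N^2\eta\,e_3)=N^2(L\eta)\,e_3+\na_\delta\p_z\eta,\\
\na_\delta\cdot\cA V=0,\qquad (\cA V)_3=LV_3\quad\text{if }\na_\delta\cdot V=0 .
\end{gathered}
\end{equation}
Moreover, for $1\le j\le m/2$,
\begin{equation}\label{A0}
\cA^j={\rm diag}(L_1^j,L_1^j,0)+\delta\mathcal B_j,\qquad L^j=L_2^j+\delta\mathcal B_j',
\end{equation}
where $\mathcal B_j,\mathcal B_j'$ are differential operators of order at most $2j$. By \eqref{N}, their coefficients are functions of $z$ bounded in $C^2$.

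For $2j+|\gamma|\le m$, let
$$
\Gamma\dot q=(V_\Gamma,\eta_\Gamma)\df(\cA^j\p_h^\gamma\dot V,\ L^j\p_h^\gamma\dot\eta),\qquad w_\Gamma\df L^j\p_h^\gamma\dot w .
$$
By \eqref{A}, $V_\Gamma=(u_\Gamma,\delta w_\Gamma)$ and $(u_\Gamma,w_\Gamma)$ is divergence-free. Also, $\Gamma\dot q$ solves \eqref{sys} with a new pressure and with $\cN$ replaced by $\Gamma\cN-(G'',0)$, where
$$
G''=f(\mathsf C\cA^j-\cA^j\mathsf C)\p_h^\gamma\dot V .
$$
The diagonal operator in \eqref{A0} commutes with $\mathsf C$. Hence, by \eqref{M1},
\begin{equation}\label{Cor}
\alpha^{-\frac12}[G'']_2\le C\delta\alpha^{-\frac12}[\dot V]_{2,m}\le C\lambda_0Y .
\end{equation}

\subsection{The estimate of $[\dot q]_{\infty,m}$}
We claim that
$$
g_\Gamma\df\Gamma\cN-v\cdot\na\Gamma\dot q-w_\Gamma\mathsf h
$$
is negligible. If $j=0$, it is one of the $R_\kappa$. If $j\ge1$, the operators $\Gamma$ and $L^j\p_h^\gamma$ are good, since each of their derivatives of order $m$ contains $\p_z$ or $\delta\na_h$. Then \eqref{good} applies, and $w_\Gamma\mathsf h$ is itself negligible.

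The equation for $\eta_\Gamma$ is $D\eta_\Gamma-(1-\rho)w_\Gamma=-(g_\Gamma)_4$. Put $\xi=\eta_\Gamma/(1-\rho)$, so that $N^2\eta_\Gamma=B\xi$. Then $(u_\Gamma,w_\Gamma,\xi)$ solves \eqref{lin} with $G=G'+G''$ and
$$
G'=-(g_\Gamma)_V-(\p_zw)\,\delta w_\Gamma\,e_3,\qquad
H=-\frac{(g_\Gamma)_4}{1-\rho}+\frac{D\rho}{(1-\rho)^2}\,\eta_\Gamma .
$$
Both $G'$ and $H$ are negligible. Lemma \ref{l3.1}, \eqref{Cor} and \eqref{M1} give
$$
\sum_\Gamma\big([\Gamma\dot q]_\infty+\alpha^{\frac12}[V_\Gamma]_2\big)\le C(\mathcal D+\lambda_0Y).
$$
By \eqref{equiv}, \eqref{A0} and $\p_z\dot w=-\dv_h\dot u$, we have for $r=2,\infty$
$$
\begin{aligned}
{}[\dot u]_{r,m}&\le C\sum_\Gamma[V_\Gamma]_r+C\delta[\dot V]_{r,m},\\
[\delta\dot w]_{r,m}&\le\sum_\Gamma[V_\Gamma]_r+C\delta[\dot u]_{r,m},\\
[\dot\eta]_{\infty,m}&\le C\sum_\Gamma[\eta_\Gamma]_\infty+C\delta[\dot\eta]_{\infty,m}.
\end{aligned}
$$
Since $\delta\le\lambda_0$, the terms with a factor $\delta$ can be absorbed. Therefore
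\begin{equation}\label{top}
[\dot q]_{\infty,m}+\alpha^{\frac12}[\dot V]_{2,m}\le C(\mathcal D+\lambda_0Y).
\end{equation}

\subsection{The estimate of $[\dot w]_{\infty,m-1}$}
Derivatives of $\dot w$ that contain $\p_z$ are derivatives of $\dot u$. It remains to treat $g=\p_h^\gamma\dot w$ with $|\gamma|\le m-1$. The flow commutes with the reflection $z\mapsto-z$, so $\cJ g$ is odd in $z$. Poincar\'e's inequality and \eqref{grad} give
$$
[g]_\infty\le\|\p_z\cJ g\|_{L^\infty_T(L^2)}\le[\p_zg]_\infty+\sum_{i=1}^3\|S_{n^-_{3i}}(\p_ig)^\sharp\|_{L^\infty_T(L^2)} ,
$$
where $\p_3=\p_z$. The first term and, by Lemma \ref{l2.1}(i), the term $i=3$ are at most $C[\dot u]_{\infty,m}$. For $i=1,2$ we have $\p_ig=D\xi-H$, where $\xi$ and $H$ are associated as above with $\Gamma=\p_i\p_h^\gamma$. By Lemma \ref{l2.1}, these two terms are at most
$$
C\lambda\big([\xi]_\infty+\|\xi(0)\|_{L^2}+[H]_1\big)\le C(\mathcal D+\lambda Y).
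$$
Together with \eqref{top}, this gives $Y\le C(\mathcal D+\lambda_0Y)$. Hence $Y\le C\mathcal D$.

\subsection{Removing the half-integral}
Let $\sigma=\sigma[\dot V]$ and $\omega=\p_1\dot u_2-\p_2\dot u_1$. From \eqref{sys},
$$
\begin{aligned}
\p_t\dot\eta&=\dot w-\cN_\eta,\\
\p_t\sigma&=-\alpha\sigma-f\p_z\dot u^\perp+N^2\na_h\dot\eta-\sigma[\cN_V],\\
\p_t\omega&=-\alpha\omega-f\dv_h\dot u-(\p_1\cN_2-\p_2\cN_1).
\end{aligned}
$$
Let $g$ be $\p^\kappa\dot\eta$ or $\p^\kappa\sigma$ with $|\kappa|\le m-1$, or $\p^\kappa\omega$ with $|\kappa|\le m-2$. In each case $g=\Lambda\dot q$ with $\Lambda$ good. So these equations and \eqref{good} give $[g]_\infty+[Dg]_\infty\le C(Y+\cR)$.

The same bound holds when $g(t)$ is the mean of $\dot u$ over $\T^3$. Indeed, $-(g'+\alpha g+fg^\perp)$ is the mean of the negligible function $(\cN_1,\cN_2)-v\cdot\na\dot u$, and taking the mean commutes with $\cJ$. By \eqref{rec},
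$$
\|(\dot\eta,\sigma)\|_{L^\infty_T(H^{m-1})}+\|\omega\|_{L^\infty_T(H^{m-2})}+\sup_{t\le T}\Big|\int_{\T^3}\dot u\Big|\le C\mathcal D .
$$

Finally, let $\hat u,\hat w$ be the Fourier coefficients of $\dot u,\dot w$. Since $k\cdot\hat u+l\hat w=0$,
$$
|\hat\sigma|^2=|l\hat u-\delta^2k\hat w|^2=l^2|\hat u|^2+2\delta^2l^2|\hat w|^2+\delta^4|k|^2|\hat w|^2 .
$$
Thus $|(\hat u,\delta\hat w)|\le|\hat\sigma|$ for $l\ne0$. For $l=0$ we have $\hat w=0$ and $|k||\hat u|=|\hat\omega|$. It follows that $\|\dot V\|_{L^\infty_T(H^{m-1})}\le C\mathcal D$, which completes the proof of \eqref{E2}.
\end{proof}

\section{Energy estimate II}\label{s5}

We return to the nonlinear system and show that a uniform bound in $H^{s-1}$ implies the decay required in \eqref{B}.

\begin{lemma}\label{l5.1}
Let $0<\delta\le1$. Consider a smooth solution of \eqref{BE}, \eqref{sym} on $[0,T]$, and let $\beta$ be given by \eqref{rearr}. If $\|q\|_{L^\infty_T(H^{s-1})}\le A$ and $A$ is at most a small constant, then
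\begin{equation}\label{dec}
\|q(t)\|_{H^m}\le CA(1+\alpha t)^{-\frac{s-1-m}{2}},\qquad 0\le m\le s-1,\quad 0\le t\le T .
\end{equation}
\end{lemma}

\begin{proof}
\noindent{\bf $\bullet$ The horizontal mean.}
Since $\p_zb\ge c$, the level set $\{b=\beta(r)\}$ is a graph $z=r+\chi(t,x,r)$. This surface and the plane $z=0$ move with the fluid, so the signed volume between them is conserved. By \eqref{rearr}, $\langle\chi\rangle_h=0$ initially, hence for all $t$. The identity
$$
\beta(r+\chi)-\beta(r)=-\theta(t,x,r+\chi)
$$
gives first $|\chi|\le CA$ and then $|N^2(r)\chi+\theta(t,x,r)|\le CA|\chi|$. For small $A$ it follows that $|\chi|\le C|\theta(t,x,r)|$ and $|\langle\theta\rangle_h|\le CA\langle|\theta|\rangle_h$. Therefore
\begin{equation}\label{mean}
\|\theta\|_{L^2}\le C\|\tilde\theta\|_{L^2},\qquad \tilde\theta\df\theta-\langle\theta\rangle_h .
\end{equation}

\noindent{\bf $\bullet$ The physical energy.}
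The function $\Phi=\int_{\beta^{-1}(b)}^z(\beta(z')-b)\,dz'$ is periodic. It satisfies $c\theta^2\le\Phi\le C\theta^2$ and $(\p_t+v\cdot\na)\Phi=-w\theta$. Hence
\begin{equation}\label{phys}
\mathcal E\df\frac12\|V\|_{L^2}^2+\int_{\T^3}\Phi\quad\text{satisfies}\quad \mathcal E'=-\alpha\|V\|_{L^2}^2 .
\end{equation}

\noindent{\bf $\bullet$ The cross term.}
Define a divergence-free field $\psi$ by
$$
\hat\psi(k,l)=\frac{\hat\theta(k,l)}{|k|^2+l^2}\Big(-\frac{lk}{|k|^2},\,1\Big)\quad(k\ne0),\qquad \hat\psi(0,l)=0 .
$$
Let $d=\|\tilde\theta\|_{\dot H^{-1}}$. Then $(\theta|\psi_3)=d^2$ and $\|\psi\|_{L^2}\le d$. Since $w$ is odd and $\dv v=0$, we have $\|w\|_{H^{-1}}\le\|u\|_{L^2}$. Also $\p_t\theta=-u\cdot\na_h\theta-w\p_zb$, and $\p_zb$ is bounded in $W^{1,\infty}$. Thus
$$
\|\p_t\psi\|_{L^2}\le C\|\p_t\theta\|_{H^{-1}}\le C\|V\|_{L^2}.
$$
By interpolation,
$$
\|v\cdot\na V\|_{L^2}\le C\|V\|_{H^1}\|V\|_{H^3}\le C\|V\|_{L^2}\|V\|_{H^4}\le C\|V\|_{L^2}.
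$$
Let $I=(u|\psi_h)+\delta^2(w|\psi_3)$, so that $|I|\le C\mathcal E$. Testing the momentum equations with $\psi$ gives
$$
I'\ge d^2-C\|V\|_{L^2}\,d-C\|V\|_{L^2}^2\ge\tfrac12d^2-C\|V\|_{L^2}^2 .
$$
Combine this with \eqref{phys}. For a small constant $c_1$, the functional $\mathcal L=\mathcal E-c_1\alpha I$ is comparable to $\|q\|_{L^2}^2$ and satisfies
$$
\mathcal L'\le-c\alpha\big(\|V\|_{L^2}^2+d^2\big).
$$
By \eqref{mean} and interpolation between $H^{-1}$ and $H^{s-1}$,
$$
\mathcal L\le C\big(\|V\|_{L^2}^2+d^2\big)^{1-\frac1s}A^{\frac2s}.
$$
So $\ell=\mathcal L/A^2$ satisfies $\ell'\le-c\alpha\,\ell^{s/(s-1)}$ and $\ell(0)\le C$. Hence $\ell\le C(1+\alpha t)^{-(s-1)}$. This is \eqref{dec} for $m=0$, and the other cases follow by interpolation.
\end{proof}

\begin{lemma}\label{l5.2}
Let $0\le\delta\le1$, and consider a solution of \eqref{BE}, \eqref{sym} with $q\in L^\infty_T(H^{s-1})$. Then $\|\p_tq\|_{H^{s-2}}\le C(\|q\|_{H^{s-1}}+\|q\|_{H^{s-1}}^2)$. If $\|q\|_{L^\infty_T(H^{s-5})}\le1$, then $(v,\eta)\in C^{s-8}([0,T]\times\T^3)$ and
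\begin{equation}\label{time}
\sum_{|\kappa|\le s-8}\|\p_{t,x,z}^\kappa(v,\eta)(t)\|_{L^\infty}\le C\|q(t)\|_{H^{s-5}} .
\end{equation}
\end{lemma}

\begin{proof}
As $\theta$ is odd in $z$, $\Pi=\int_0^z\theta$ is periodic. Subtracting $\Pi$ from the pressure, we obtain
$$
\p_tV=-\mathbb P_\delta\big(\alpha V+f\mathsf CV+v\cdot\na V+(\na_h\Pi,0)\big).
$$
Here $\mathbb P_\delta$ is the orthogonal projection onto the closure of $\{(u,\delta w):\dv(u,w)=0\}$. It is a Fourier multiplier of norm one, also for $\delta=0$. Moreover $\p_t\eta=w-v\cdot\na\eta-\nu w\eta$ and $\|w\|_{H^m}\le\|u\|_{H^{m+1}}$. Since $H^m$ is an algebra for $m\ge2$, the first claim follows, and $q\in C([0,T];H^{s-2})$. Differentiating both equations in time, we get by induction that $\p_t^jq\in C([0,T];H^m)$ and
$$
\|\p_t^jq\|_{H^m}\le C\|q\|_{H^{m+j}},\qquad m\ge2,\quad m+j\le s-5 .
$$
The embedding $H^2\subset C^0$ now gives \eqref{time}.
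\end{proof}

\section{Proof of Theorem \ref{t1}}\label{s6}

We may assume $\varepsilon>0$, since only the upper bound on the data is used.

\subsection{Uniform bounds for $\delta>0$}
Let $0<\delta\le c_0\alpha$, and assume first that the data, and hence $\beta$, are smooth. After a dilation of $x$ and $t$, system \eqref{BE} is the Euler--Boussinesq system on a flat torus with additional terms of order zero. The classical energy method (as in \cite[Chapter 3]{MB}) gives a local smooth solution, which continues as long as $\|(v,\theta)\|_{W^{1,\infty}}$ stays bounded. It is unique among Lipschitz solutions, and so it satisfies \eqref{sym}.

Suppose that $\|q\|_{L^\infty_T(H^{s-1})}\le2C_1\varepsilon$, where $C_1$ is fixed below. By Lemmas \ref{l5.1} and \ref{l5.2},
\begin{equation}\label{coef}
\sum_{|\kappa|\le s-8}\|\p_{t,x,z}^\kappa(v,\eta)(t)\|_{L^\infty}\le CC_1\varepsilon(1+\alpha t)^{-2}.
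\end{equation}
Thus \eqref{B} holds for $v$ and $\rho=\p_z\eta+\nu\eta$, with $\lambda=CC_1\varepsilon/\alpha\le CC_1c_0$. Furthermore, all spatial derivatives of $(v,\eta)$ of order at most $s-9$ are small coefficients.

We apply Lemma \ref{l4.1} with $m=s$, $\dot q=q$ and $\cN=\cQ(q,q)$. Here $\mathsf h=\p_zq+\nu\eta\,e_4$. So $R_0=-w\p_zq$, and for $\kappa\ne0$,
$$
\begin{aligned}
R_\kappa={}&\p^\kappa u\cdot\na_hq+\sum_{0<\kappa'<\kappa}\binom{\kappa}{\kappa'}\p^{\kappa'}v\cdot\na\p^{\kappa-\kappa'}q\\
&+\sum_{\kappa'<\kappa}\binom{\kappa}{\kappa'}\p^{\kappa'}w\;\p^{\kappa-\kappa'}(\nu\eta)\,e_4 .
\end{aligned}
$$
Up to coefficients depending on $z$ and bounded in $C^1$, each term is a product of two factors of total order at most $s+1$. Each factor is a derivative of $q$ of order at most $s$, or a derivative of $w$ of order at most $s-1$. One of the two has order at most $s/2\le s-9$, and is therefore small. By \eqref{M2}, $\cR\le C\lambda Y$.

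For small $\lambda$, \eqref{E2} and \eqref{data} now give
$$
\|q\|_{L^\infty_T(H^{s-1})}\le C\|q(0)\|_{H^s}\le C_2\varepsilon ,
$$
where $C_2$ does not depend on $C_1$. Choose $C_1\ge C_2$ with $\|q(0)\|_{H^{s-1}}\le C_1\varepsilon$, and then choose $c_0$ small. By continuity, the solution is global and $\|q(t)\|_{H^{s-1}}\le C_1\varepsilon$ for all $t$. Lemma \ref{l5.1} yields \eqref{decay}.

\subsection{Existence}
For general data, truncate the Fourier series of $u_0$ and $b_0-\beta_*$. This preserves the hypotheses, and the corresponding rearrangements converge uniformly to $\beta$. For the resulting solutions, $(V,\theta)$ is bounded in $L^\infty(\R^+;H^{s-1})$, and by Lemma \ref{l5.2} its time derivative is bounded in $L^\infty(\R^+;H^{s-2})$. A subsequence therefore converges in $C([0,T];H^{s-2})$ for every $T$. We pass to the limit in the buoyancy equation and in the momentum equations tested with divergence-free fields. The limit solves \eqref{BE} and satisfies \eqref{decay}. It is unique, being Lipschitz. This proves (i) for $\delta>0$.

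These bounds are uniform in $\delta$. The same compactness argument, as $\delta\to0$, gives a global solution of \eqref{PE} satisfying \eqref{decay}.

\subsection{The hydrostatic limit}
Let $(v^0,b^0)$ be \emph{any} solution of \eqref{PE}, \eqref{sym} on $[0,T]$ with the given data, such that $(u^0,\theta^0)\in L^\infty_T(H^{s-1})$ and
\begin{equation}\label{class}
\|(u^0,\theta^0)(t)\|_{H^{s-5}}\le2C_0\varepsilon(1+\alpha t)^{-2},\qquad t\le T .
\end{equation}
Here $C_0$ is the constant already obtained in \eqref{decay}. By Lemma \ref{l5.2}, both $(v^0,\eta^0)$ and $(v^\delta,\eta^\delta)$ obey a bound of the form \eqref{coef}.

The function $(\p_t+v^0\cdot\na+\alpha)w^0$ is odd in $z$, so
$$
\Theta\df\int_0^z(\p_t+v^0\cdot\na+\alpha)w^0\,dz'
$$
is periodic, and $\|\na_h\Theta(t)\|_{H^{s-10}}\le C\varepsilon(1+\alpha t)^{-2}$. With the pressure $p^0-\delta^2\Theta$, the vector $q^0=(u^0,\delta w^0,\eta^0)$ solves \eqref{sys} with right side
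$$
\cN^0=\cQ(q^0,q^0)+\delta^2(\na_h\Theta,0,0).
$$
Set $\dot q=q^\delta-q^0$ and $\bar q=\frac12(q^\delta+q^0)$. Then $\dot q(0)=0$, and by bilinearity $\dot q$ solves \eqref{sys} with
$$
\cN=\cQ(\bar q,\dot q)+\cQ(\dot q,\bar q)-\delta^2(\na_h\Theta,0,0).
$$

Apply Lemma \ref{l4.1} with $m=s-10$, background field $v=\frac12(v^\delta+v^0)$, $\rho=\p_z\bar\eta+\nu\bar\eta$ and $\lambda=C\varepsilon/\alpha$. The terms $v\cdot\na\p^\kappa\dot q$ and $(\p^\kappa\dot w)\mathsf h$ occur in $\p^\kappa\cQ(\bar q,\dot q)$ and $\p^\kappa\cQ(\dot q,\bar q)$ respectively, so they cancel in $R_\kappa$. Every remaining bilinear term has two factors. One is a derivative of $(v,\bar\eta)$ of order at most $m+1=s-9$, which is small. The other is a derivative of $\dot q$ of order at most $m$, or of $\dot w$ of order at most $m-1$. Hence
$$
\cR\le C\lambda Y+C\delta^2\varepsilon/\alpha .
$$
For small $c_0$, \eqref{E2} gives
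\begin{equation}\label{conv}
\|q^\delta-q^0\|_{L^\infty_T(H^{s-11})}\le C\delta^2\varepsilon/\alpha .
\end{equation}
The global solution of \eqref{PE} constructed above satisfies \eqref{class} for every $T$. After enlarging $C_0$, this proves \eqref{limit}.

\subsection{Uniqueness for $\delta=0$}
Consider a second solution of \eqref{PE} in the class of Theorem \ref{t1}. Let $T_*\ge0$ be the largest time up to which it agrees with the constructed one, and suppose that $T_*<\infty$. By Lemma \ref{l5.2} it is continuous in $H^{s-2}$, so it satisfies \eqref{class} on $[0,T]$ for some $T>T_*$. By \eqref{conv}, both solutions equal $\lim_{\delta\to0}(u^\delta,b^\delta)$ on $[0,T]$. This contradicts the choice of $T_*$, and Theorem \ref{t1} is proved. \qed

\appendix
\section{}

\begin{proof}[Proof of \eqref{equiv}]
Let $\Sigma=[g]_{r,m}$, let $\Sigma_0$ be the sum on the right side of \eqref{equiv}, and put
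$$
d_l=\sum_{|\gamma|\le m-l}[\p_z^l\p_h^\gamma g]_r,\qquad 0\le l\le m .
$$
Then $\Sigma=\sum_ld_l$ and $d_0\le\Sigma_0$. The operator $L_i^j$ equals $(-N^{-2})^j\p_z^{2j}$ plus lower powers of $\p_z$. So \eqref{N} and \eqref{M1} give
\begin{equation}\label{a1}
d_{2j}\le C\Big(\Sigma_0+\sum_{l<2j}d_l\Big),\qquad 1\le j\le m/2 .
\end{equation}

For odd $l$ we interpolate in the Lagrangian variables, in which $J$ commutes with derivatives. For $|\kappa|\le2$ and any function $\phi$, the chain rule and \eqref{F} give
$$
\p_y^\kappa\phi^\sharp=(\p^\kappa\phi)^\sharp+\sum_{|\kappa'|\le2}a_{\kappa\kappa'}(\p^{\kappa'}\phi)^\sharp,\qquad
|a_{\kappa\kappa'}|+|\p_ta_{\kappa\kappa'}|\le C\lambda .
$$
By \eqref{M1},
\begin{equation}\label{a2}
\|\p_y^\kappa J\phi^\sharp-J(\p^\kappa\phi)^\sharp\|_{L^r_T(L^2)}\le C\lambda[\phi]_{r,2}.
\end{equation}
Let $\vartheta>0$. Apply Plancherel's theorem to $J\phi^\sharp$, using $|l|(1+|k|)\le\vartheta l^2+C_\vartheta(1+|k|^2)$, and then use \eqref{a2}. We obtain
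$$
\sum_{|\gamma|\le1}[\p_z\p_h^\gamma\phi]_r\le C\vartheta[\p_z^2\phi]_r+C_\vartheta\sum_{|\gamma|\le2}[\p_h^\gamma\phi]_r+C_\vartheta\lambda[\phi]_{r,2}.
$$
Take $\phi=\p_z^{2j-2}\p_h^{\gamma'}g$ and sum over $|\gamma'|\le m-2j$. This gives
\begin{equation}\label{a3}
d_{2j-1}\le C\vartheta\,d_{2j}+C_\vartheta(d_{2j-2}+\lambda\Sigma).
\end{equation}
For a small fixed $\vartheta$, \eqref{a1} and \eqref{a3} imply
$$
d_{2j-1}+d_{2j}\le C\Big(\Sigma_0+\lambda\Sigma+\sum_{l\le2j-2}d_l\Big).
$$
Since $m$ is even, induction on $j$ yields $\Sigma\le C(\Sigma_0+\lambda\Sigma)$. The last term is absorbed when $\lambda_0$ is small.
\end{proof}

\end{document}
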